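\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb,fullpage}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{exa}[thm]{Example}
\numberwithin{equation}{section}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbE}{\mathbb{E}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\ri}{\mathrm{i}}
\newcommand{\re}{\mathrm{e}}
\newcommand{\rd}{\mathrm{d}}
\newcommand{\ac}{\mathrm{ac}}
\DeclareMathOperator{\tr}{Tr}
\DeclareMathOperator{\Sp}{Sp}

\begin{document}

\title{Rational factorization and Anderson localization\\ for long-range hopping in one dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove localization at arbitrarily weak disorder for one-dimensional Anderson models with real hopping of infinite range. When the symbol of the hopping is rational, the Hamiltonian is a quotient of two banded difference operators, like the Lax operators of the rational reductions of the 2D-Toda hierarchy. This gives it finite transfer matrices, which generate a Zariski dense subgroup of a symplectic group. We deduce exponential dynamical localization away from an explicit exceptional set of energies, and pure point spectrum for every Bernoulli potential. We then drop rationality and use instead a factorization of the coupling between two half-lines. For bounded potentials with a bounded density, we show that the spectrum is pure point whenever the hopping is $O(|k|^{-r})$ with $r>2$, as conjectured by Yeung and Oono.

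\medskip\noindent\textbf{Keywords.} Anderson localization, long-range hopping, rational reductions, Bernoulli potentials, Lyapunov exponents.

\smallskip\noindent\emph{Mathematics Subject Classification:} 82B44 (primary), 47B80, 37H15, 47B35.
\end{abstract}

\section{Introduction}

The one-dimensional Anderson equation,
\begin{equation}\label{eq:anderson}
\sum_{k\in\bbZ}t_k\,\psi(n+k)+V_n\,\psi(n)=E\,\psi(n),\qquad n\in\bbZ,
\end{equation}
with independent and identically distributed $V_n$, is the basic model of a quantum particle in a disordered wire. For nearest-neighbour hopping any amount of disorder localizes every state \cite{KS}, even if $V_n$ takes only two values \cite{CKM}. The proofs treat \eqref{eq:anderson} as a recursion of finite order, which it no longer is when infinitely many $t_k$ are non-zero. Yeung and Oono \cite{YO} conjectured in 1987 that the spectrum is still pure point, at any disorder, when $t_k$ decays like $|k|^{-r}$ with $r>2$. To our knowledge this has been open in general even for exponentially decaying $t_k$.

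We approach the case of rational hopping with an idea from integrable systems. Brini, Carlet, Romano and Rossi \cite{BCRR} showed that a 2D-Toda Lax operator, which has infinitely many diagonals, is governed by finitely many fields once it is written as a quotient $AB^{-1}$ of banded operators. Its eigenvalue problem then becomes a finite recursion for the pencil of $A$ and $B$. Our starting point is that if the hopping operator has this form, then so does the random Hamiltonian:
\begin{equation}\label{eq:intro}
T=AB^{-1}\quad\Longrightarrow\quad H=T+V=(A+VB)B^{-1}.
\end{equation}

\subsection{Main results}

Throughout, $t_k=t_{-k}$ is real, and the law $\mu$ of $V_n$ has bounded support and is not a point mass. Nothing is assumed about the strength of the disorder.

Our first result, Theorem~\ref{thm:rat}, concerns hopping with a rational symbol. This includes every finite sum of decaying exponentials and all hopping of finite range. Here \eqref{eq:intro} produces independent transfer matrices of finite size. They preserve a symplectic form, and any two of them generate a Zariski dense subgroup of the symplectic group. From this we obtain exponential dynamical localization outside an explicit set $\cE$ of energies. The set $\cE$ is empty if the hopping has finite range or $\mu$ is H\"older continuous, and it has at most two points if $\mu$ is Bernoulli. In all these cases the whole spectrum is almost surely pure point.

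Our second result, Theorem~\ref{thm:power}, states that the spectrum is almost surely pure point if $\mu$ has a bounded density and $\sum_k|k|^{1+\varepsilon}|t_k|<\infty$ for some $\varepsilon>0$. This proves the Yeung--Oono conjecture for such potentials, in the full range $r>2$. There are no transfer matrices now. For a rational symbol, the block of $T$ that joins two half-lines has finite rank. In general it still factors through a square-summable weight. We show that the particle has zero asymptotic velocity, and that this factorization turns zero velocity into localization.

Section~\ref{sec:rat} constructs the factorization, identifies the group of transfer matrices and proves Theorem~\ref{thm:rat}. Section~\ref{sec:power} proves Theorem~\ref{thm:power} in four steps, and closes with the cases that remain open.

\subsection{Relation to other work}

For long-range hopping, Aizenman and Molchanov \cite{AM} proved localization at large disorder and at extreme energies. In one dimension, Simon and Spencer \cite{SS} excluded absolutely continuous spectrum for unbounded potentials. Jak\v si\'c and Molchanov \cite{JM} obtained pure point spectrum under faster decay than ours and further hypotheses on the potential or the symbol. For Bernoulli potentials the closest work we know is by Liu, Shi and Zhang \cite{LSZ}.\footnote{We describe \cite{YO,JM,LSZ} from recollection. No proof below depends on them.} They prove localization near the spectral edge, and single out rational symbols because these satisfy a unique continuation principle. Localization on strips with singular potentials is due to Klein, Lacroix and Speis \cite{KLS}; see also Macera and Sodin \cite{MS}. The reduction of a single exponential $t_k=\rho^{|k|}$ to a three-term recursion is familiar in physics \cite{BDS}.

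Several of our tools are adapted from elsewhere. Groups generated by two companion matrices are the hypergeometric groups of Levelt and Beukers--Heckman \cite{BH}, and Section~\ref{sec:group} follows their arguments. Lemma~\ref{lem:three} is a two-matrix form of the avalanche principle \cite{GS}. Proposition~\ref{prop:double} is an elimination of double resonances in the manner of \cite{BS,B+,JZ}. In Section~\ref{sec:power}, the asymptotic velocity is used as in \cite{AK,Ka}, and rank-one scattering as in \cite{JL}. The vanishing of a trace on the singular spectrum goes back to \cite{CP}, and the comparison of escape time with level spacing to Thouless \cite{Th}. From \cite{BCRR} we take the factorization used in Section~\ref{sec:rat}, but none of the theorems on Toda flows.

\section{Rational hopping}\label{sec:rat}

\subsection{The model}

Let $\Lambda\psi(n)=\psi(n+1)$ be the shift on $\ell^2(\bbZ)$, and put
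\[
T=\sum_kt_k\Lambda^k,\qquad H=T+V,\qquad t(z)=\sum_kt_kz^k .
\]
The letters $C$ and $c$ denote positive constants that may change from line to line.

\begin{defin}
The hopping is \emph{rational} if $(t_k)$ is summable and $t(z)$ agrees on $|z|=1$ with a non-constant rational function. We write $t_\infty\in\bbR\cup\{\infty\}$ for the value of this function at $z=\infty$.

If $t_\infty=\infty$, the \emph{exceptional set} $\cE$ is empty. Otherwise $\cE$ is the complement of the set of energies that have a neighbourhood $I$ with
\begin{equation}\label{eq:moment}
\sup_{E\in I}\int|v-E+t_\infty|^{-\eta}\,\rd\mu(v)<\infty\qquad\text{for some }\eta>0 .
\end{equation}
\end{defin}

The set $\cE$ is closed and contained in $t_\infty+\operatorname{supp}\mu$. It is empty if $\mu$ is H\"older continuous.

\begin{thm}\label{thm:rat}
Let the hopping be rational. For every compact $I\subset\bbR\setminus\cE$ there are $C,c>0$ such that
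\begin{equation}\label{eq:edl}
\bbE\sup_{|f|\le1}\big|\langle\delta_x,f(H)1_I(H)\delta_y\rangle\big|\le C\re^{-c|x-y|},\qquad x,y\in\bbZ,
\end{equation}
where $f$ runs over Borel functions. Almost surely, the spectral subspace of $\bbR\setminus\cE$ has an orthonormal basis of exponentially decaying eigenfunctions. If $\cE$ is countable, and in particular if $\mu$ is Bernoulli, then $H$ almost surely has pure point spectrum.
\end{thm}

If $m=\gcd\{k\neq0:t_k\neq0\}$ is larger than one, $H$ is a direct sum of $m$ operators of the same kind, with the same $t_\infty$. For the rest of this section we therefore assume that $m=1$.

\subsection{The factorization}

Since $t$ is real on the unit circle and $t(z)=t(1/z)$, we can write
\[
t(z)=\frac{a(z+z^{-1})}{b(z+z^{-1})}
\]
with coprime real polynomials $a$ and $b$, where $b$ has no zero in $[-2,2]$. Let $d=\max(\deg a,\deg b)\ge1$ and
\[
A=a(\Lambda+\Lambda^{-1})=\sum_{|j|\le d}a_j\Lambda^j,\qquad
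B=b(\Lambda+\Lambda^{-1})=\sum_{|j|\le d}b_j\Lambda^j .
\]
Then $B$ is invertible on $\ell^2(\bbZ)$ and \eqref{eq:intro} holds. With $\psi=B\phi$, Eq.~\eqref{eq:anderson} becomes
\begin{equation}\label{eq:rec}
\sum_{|j|\le d}\big(a_j+(V_n-E)b_j\big)\phi(n+j)=0,\qquad n\in\bbZ .
\end{equation}
Set $\hat a(z)=z^da(z+z^{-1})$ and $\hat b(z)=z^db(z+z^{-1})$. Call $x\in\bbR$ \emph{admissible} if $a_d+xb_d\neq0$. For admissible $x$, let $M(x)$ be the companion matrix of
\[
p_x(z)=\frac{\hat a(z)+x\hat b(z)}{a_d+xb_d},
\]
which is monic and palindromic of degree $2d$. In terms of $\Phi_n=(\phi(n-d),\dots,\phi(n+d-1))^T$, Eq.~\eqref{eq:rec} reads
\[
\Phi_{n+1}=M(V_n-E)\,\Phi_n
\]
whenever $V_n-E$ is admissible. The entries of $M(x)$ are affine functions of
\begin{equation}\label{eq:s}
s(x)=\begin{cases}x&\text{if }t_\infty=\infty,\\ (x+t_\infty)^{-1}&\text{otherwise.}\end{cases}
\end{equation}

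\begin{rmk}
The order of the factors matters. Writing $T=B^{-1}A$ gives $(A+B(V-E))\psi=0$, in which each equation involves up to $2d+1$ values of the potential. In \eqref{eq:rec} the $n$-th equation involves only $V_n$, so the transfer matrices are independent.
\end{rmk}

\begin{exa}[A single exponential]
Let $t_k=\rho^{|k|}$ with $0<\rho<1$. Then $A=1-\rho^2$, $B=1+\rho^2-\rho(\Lambda+\Lambda^{-1})$ and $t_\infty=0$. The vector $B\delta_0$ solves \eqref{eq:anderson} whenever $V_{\pm1}=E$ and $V_0=E-(1-\rho^2)/(1+\rho^2)$. A Bernoulli potential with these two values therefore has infinitely many finitely supported eigenfunctions at an energy $E\in\cE$. So the transfer matrix description can really break down on $\cE$.
\end{exa}

\subsection{The group of transfer matrices}\label{sec:group}

The polynomial $\hat a(z)\hat b(w)-\hat b(z)\hat a(w)$ vanishes on $zw=1$. We can thus define a non-zero skew form $\omega$ on $\bbR^{2d}$ by
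\begin{equation}\label{eq:omega}
\hat a(z)\hat b(w)-\hat b(z)\hat a(w)=(zw-1)\sum_{i,j=0}^{2d-1}\omega_{ij}z^iw^j .
\end{equation}

\begin{prop}\label{prop:group}
The form $\omega$ is non-degenerate and is preserved by every $M(x)$. If $x\neq y$ are admissible, then $M(x)$ and $M(y)$ generate a Zariski dense subgroup of $\Sp(\omega)$.
\end{prop}

\begin{proof}
Replace $z^iw^j$ by $\phi(n-d+i)\phi'(n-d+j)$ in \eqref{eq:omega}. This gives
\[
(A\phi)(n)\,(B\phi')(n)-(B\phi)(n)\,(A\phi')(n)=\omega(\Phi_{n+1},\Phi'_{n+1})-\omega(\Phi_n,\Phi'_n).
\]
The left side vanishes if $(A+xB)\phi$ and $(A+xB)\phi'$ vanish at $n$. Hence $M(x)$ preserves $\omega$.

The polynomials $p_x$ and $p_y$ are coprime. Indeed $p_x(0)=1$, and a non-zero common root would give a common root of $a$ and $b$. The difference $M(x)-M(y)$ has rank one. If $U$ is a common invariant subspace, this difference therefore vanishes on $U$ or on $\bbR^{2d}/U$. If $U$ were proper and non-zero, $p_x$ and $p_y$ would share a factor. So the two matrices act irreducibly. The kernel of $\omega$ is invariant, and must be zero.

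Put $M=M(y)$ and $N_v=\omega(v,\cdot)\,v$. The matrix $M^{-1}M(x)$ is symplectic and differs from the identity by rank one. It thus equals $1+\theta N_u$ for some $u\neq0$ and $\theta\neq0$. Let $u_k=M^ku$ for $k\in\bbZ$. The span of the $u_k$ is invariant under both generators, so it is all of $\bbR^{2d}$. The Lie algebra $\mathfrak g$ of the Zariski closure contains $N_u$, and by conjugation it contains every $N_{u_k}$.

We claim that the symmetric set $\mathcal S=\{k:\omega(u,u_k)\neq0\}$ generates $\bbZ$. The determinant formula for a rank-one perturbation gives, for small $\zeta$,
\[
\frac{p_x(\zeta)}{p_y(\zeta)}=\frac{\det(1-\zeta M(x))}{\det(1-\zeta M)}=1-\theta\sum_{k\ge1}\omega(u,u_k)\,\zeta^k .
\]
The left side is a constant multiple of $(t(\zeta)+x)/(t(\zeta)+y)$. If $\mathcal S\subset m\bbZ$ with $m\ge2$, then $t$ is a function of $\zeta^m$, which we have excluded.

Now let $U\ni u$ be a subspace which is maximal with the property that $N_v\in\mathfrak g$ for all $v\in U$. We have
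\[
[N_v,N_{v'}]=\omega(v,v')\,(N_{v+v'}-N_v-N_{v'}).
\]
Suppose that $u_k$ is not $\omega$-orthogonal to $U$. Then $N_v\in\mathfrak g$ for a dense set of $v\in U+\bbR u_k$, hence for all of them, and so $u_k\in U$. The set $\{k:u_k\in U\}$ thus contains $0$ and is stable under adding elements of $\mathcal S$. It follows that $U=\bbR^{2d}$. The $N_v$ span $\mathfrak{sp}(\omega)$, so $\mathfrak g=\mathfrak{sp}(\omega)$.
\end{proof}

From now on we use a Euclidean norm on $\bbR^{2d}$ for which some symplectic basis is orthonormal. The singular values $s_1\ge\dots\ge s_{2d}$ of a symplectic matrix then satisfy $s_{2d+1-i}=s_i^{-1}$. The entries of $M(x)^{-1}$ are also affine in $s(x)$.

\subsection{Large deviations}

We use the following known result. Its first part is due to Goldsheid and Margulis \cite{GM}. Its second part is Furstenberg's theorem, applied to the irreducible representation spanned by $\mathcal L$; see \cite[Part~A, Chapters~III--IV]{BL} or \cite[Chapter~4]{BQ}.

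\begin{thm}\label{thm:GM}
Let $S_k$ be a product of $k$ independent, identically distributed matrices in $\Sp(2d,\bbR)$, with $\bbE\log\|S_1\|<\infty$. Suppose that the support of their law generates a Zariski dense subgroup, and set $\Sigma_j=\lim_k k^{-1}\bbE\log\|\wedge^jS_k\|$. Then $\gamma=\Sigma_d-\Sigma_{d-1}>0$. Moreover $k^{-1}\bbE\log\|(\wedge^dS_k)\xi\|\to\Sigma_d$, uniformly on the compact set $\mathcal L$ of unit decomposable $d$-vectors $\xi$ that represent Lagrangian subspaces.
\end{thm}

\begin{lem}\label{lem:three}
Let $g,h\in\Sp(2d,\bbR)$ satisfy $s_d(g),s_d(h)\ge\sigma$ and
\[
\|\wedge^d(hg)\|\ge\kappa\,\|\wedge^dh\|\,\|\wedge^dg\|,\qquad\text{where }\kappa\sigma^2\ge4 .
\]
Then $\|v\|\le3(\kappa\sigma)^{-1}\big(\|hv\|+\|g^{-1}v\|\big)$ for all $v$.
\end{lem}

\begin{proof}
Let $U$ be spanned by the first $d$ left singular vectors of $g$, and $U'$ by the first $d$ right singular vectors of $h$. Let $P$ and $P'$ be the orthogonal projections onto them. Then
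\[
\|(1-P)v\|\le\sigma^{-1}\|g^{-1}v\|,\qquad\|P'v\|\le\sigma^{-1}\|hv\| .
\]
After division by its norm, $\wedge^dg$ is within $\sigma^{-2}$ of a rank-one partial isometry with range $\wedge^dU$. Likewise $\wedge^dh$ is within $\sigma^{-2}$ of one with initial space $\wedge^dU'$. Hence
\[
|\det(P':U\to U')|\ge\kappa-2\sigma^{-2}\ge\kappa/2 .
\]
The singular values of this map are at most one, so each of them is at least $\kappa/2$. Therefore $\|Pv\|\le2\kappa^{-1}(\|P'v\|+\|(1-P)v\|)$. The claim follows since $\kappa\le1$.
\end{proof}

Fix $E_0\notin\cE$. By \eqref{eq:moment}, $V_0-E_0$ is almost surely admissible. Its support therefore contains two admissible points, and Theorem~\ref{thm:GM} applies at $E_0$ by Proposition~\ref{prop:group}. Let $\Sigma_j$ and $\gamma$ be the resulting numbers, and set $\lambda=\gamma/20$. Write $M_j=M(V_j-E)$ and
\[
g=M_{n-1}\cdots M_{n-k},\qquad h=M_{n+k-1}\cdots M_n .
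\]

\begin{defin}
The site $n$ is \emph{$(k,E)$-regular} if $g$ and $h$ are defined and
\begin{equation}\label{eq:reg}
\|hv\|^2+\|g^{-1}v\|^2>\re^{2\lambda k}\|v\|^2\qquad\text{for all }v\neq0 .
\end{equation}
\end{defin}

\begin{lem}\label{lem:ldt}
There are a compact interval $I$ with $E_0$ in its interior, and $c_1>0$, such that for all large $k$ and all $E\in I$,
\[
\bbP\big(n\text{ is not }(k,E)\text{-regular}\big)\le\re^{-c_1k}.
\]
\end{lem}

\begin{proof}
Let $S_k=M_{k-1}\cdots M_0$. By Theorem~\ref{thm:GM} we can choose $m$ such that, at $E=E_0$,
\[
\bbE\log\|\wedge^jS_m\|<m(\Sigma_j+\lambda)\quad(j=d-1,d),\qquad
\min_{\xi\in\mathcal L}\bbE\log\|(\wedge^dS_m)\xi\|>m(\Sigma_d-\lambda).
\]
By \eqref{eq:moment} and \eqref{eq:s}, these logarithms have an exponential moment which is bounded uniformly in $\xi$ and in $E$ near $E_0$. Their expectations are thus continuous in $(E,\xi)$, and the inequalities persist on some interval $I$. Using $\re^y\le1+y+y^2\re^{|y|}$, we find $\theta>0$ such that on $I$
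\[
\bbE\|\wedge^jS_m\|^\theta\le\re^{\theta m(\Sigma_j+2\lambda)},\qquad
\bbE\|(\wedge^dS_m)\xi\|^{-\theta}\le\re^{-\theta m(\Sigma_d-2\lambda)} .
\]
Symplectic matrices map Lagrangian subspaces to Lagrangian subspaces, so both bounds can be iterated over independent blocks of length $m$. By Markov's inequality, outside an event of probability $C\re^{-\theta\lambda k}$,
\[
\log\|\wedge^jS_k\|\le k(\Sigma_j+3\lambda)\quad(j=d-1,d),\qquad\log\|\wedge^dS_k\|\ge k(\Sigma_d-3\lambda).
\]
Apply this to $g$, $h$ and $hg$. Since $s_d(g)=\|\wedge^dg\|/\|\wedge^{d-1}g\|$, Lemma~\ref{lem:three} applies with $\sigma=\re^{14\lambda k}$ and $\kappa=\re^{-12\lambda k}$. As $\kappa\sigma=\re^{2\lambda k}$, we get \eqref{eq:reg} for large $k$.
\end{proof}

\subsection{Dynamical localization}

Lemma~\ref{lem:ldt} concerns one energy at a time. We now treat all energies at once, using two windows of different sizes.

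\begin{prop}\label{prop:double}
There are an integer $R$ and $c>0$ with the following property. Let $k$ be large, $K=Rk$ and $n\ge K+k$. With probability at least $1-\re^{-ck}$, for every $E\in I$ one of the inequalities
\begin{align}
\|\Phi_0\|&\le\re^{-\lambda k/2}\big(\|\Phi_{-K}\|+\|\Phi_K\|\big),\label{eq:alt1}\\
\|\Phi_n\|&\le\re^{-\lambda k/2}\big(\|\Phi_{n-k}\|+\|\Phi_{n+k}\|\big)\label{eq:alt2}
\end{align}
holds for all solutions of \eqref{eq:rec}.
\end{prop}

\begin{proof}
First fix $E\in I$. By \eqref{eq:moment} and Markov's inequality there is $C_1$ such that, outside an event of probability $\re^{-k}$,
\[
\prod_{j=n-k}^{n+k-1}\big(2+|s(V_j-E)|\big)\le\re^{C_1k}.
\]
Suppose this holds and $|E'-E|\le\re^{-C_2k}$, where $C_2$ is a large constant. Replacing $E$ by $E'$ changes each $s(V_j-E)$ by at most $2\re^{2C_1k}|E'-E|$. By telescoping, it changes $h$ and $g^{-1}$ by at most $1$ in norm. If $n$ is also $(k,E)$-regular, then \eqref{eq:alt2} holds at $E'$, because $\re^{\lambda k}-2\ge\re^{\lambda k/2}$. Thus for each fixed $E\in I$,
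\begin{equation}\label{eq:stable}
\bbP\big(\text{\eqref{eq:alt2} is not ensured in this way on }[E-\re^{-C_2k},E+\re^{-C_2k}]\big)\le\re^{-c_1k}+\re^{-k}.
\end{equation}
This event depends only on the $V_j$ with $n-k\le j<n+k$.

Choose $R\ge2C_2/c_1$, and let $\mathcal B$ be the set of $E\in I$ for which $0$ is not $(K,E)$-regular. Off $\mathcal B$, inequality \eqref{eq:alt1} holds. By Lemma~\ref{lem:ldt} and Fubini's theorem, $\bbE|\mathcal B|\le|I|\re^{-c_1K}$. Hence $|\mathcal B|\le\re^{-C_2k}$ outside an event of probability $|I|\re^{-c_1K/2}$.

Regularity of $0$ means that a certain symmetric $2d\times2d$ matrix is positive definite. The entries of this matrix are rational in $E$, with at most $2K$ poles. After clearing denominators, its determinant is a polynomial of degree at most $8dK$. Let $\mathcal N\subset I$ consist of the endpoints of $I$, the energies at which some $M_j$ in the window is undefined, and the zeros of this polynomial if it is not identically zero. On each component of $I\setminus\mathcal N$, regularity either holds throughout or fails throughout. So every point of $\mathcal B$ lies within $|\mathcal B|$ of $\mathcal N$.

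The set $\mathcal N$ has at most $CK$ points and depends only on the $V_j$ with $-K\le j<K$. It is therefore independent of the window around $n$. Condition on $\mathcal N$ and apply \eqref{eq:stable} at each of its points.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rat}]
By compactness it suffices to prove \eqref{eq:edl} for the interval of Lemma~\ref{lem:ldt}. Put $e_x=B^{-1}\delta_x$. By \eqref{eq:intro},
\begin{equation}\label{eq:e}
\sum_jb_je_{n+j}=\delta_n,\qquad\sum_j(a_j+V_nb_j)e_{n+j}=H\delta_n .
\end{equation}
Let $\nu_{xy}$ be the spectral measure of $H$ for the pair $(e_x,e_y)$. It is real and symmetric in $x$ and $y$, with total variation at most $\|e_0\|^2$. Write
\[
\rd\nu_{xy}=\phi_E(x,y)\,\rd\nu(E),\qquad\nu=\sum_x2^{-|x|}\nu_{xx}.
\]
By \eqref{eq:e}, for $\nu$-almost every $E$ the kernel $\phi_E(x,y)$ solves \eqref{eq:rec} in each variable.

Let $n$ be large and $k=\lfloor n/(R+1)\rfloor$, and work on the event of Proposition~\ref{prop:double}. For each $E\in I$, apply \eqref{eq:alt1} to $\phi_E(\cdot,n)$ or \eqref{eq:alt2} to $\phi_E(0,\cdot)$. This bounds $|\phi_E(0,n)|$ by $C\re^{-\lambda k/2}$ times a sum of $8d$ terms $|\phi_E(x,y)|$, with positions $(x,y)$ independent of $E$. Integration gives $|\nu_{0n}|(I)\le C\re^{-\lambda k/2}$. Off the event we use $|\nu_{0n}|(I)\le\|e_0\|^2$. By stationarity and symmetry,
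\[
\bbE|\nu_{xy}|(I)\le C\re^{-c|x-y|}.
\]
The first identity in \eqref{eq:e} now gives \eqref{eq:edl}.

The remaining claims follow in the standard way \cite[Chapter~7]{AW}. Almost surely, for every $x$, the supremum in \eqref{eq:edl} decays exponentially in $y$. By the RAGE theorem there is no continuous spectrum in $I$. The vectors $1_{\{E\}}(H)\delta_x$ with $E\in I$ decay exponentially and span the eigenspaces, and we orthonormalize them. Finally, a countable set carries no continuous measure.
\end{proof}

\section{Power-law hopping}\label{sec:power}

\begin{thm}\label{thm:power}
Suppose that $\sum_k|k|^{1+\varepsilon}|t_k|<\infty$ for some $\varepsilon>0$, and that $\mu$ has a bounded density. Then $H$ almost surely has pure point spectrum.
\end{thm}

\subsection{Factorization across a cut}

Let $\beta=(1+\varepsilon)/2$. A \emph{cut} is a point $e\in\bbZ+\frac12$, and $w_e$ denotes multiplication by $|u-e|^{-\beta}$. Since $\beta>\frac12$, this weight is square-summable. Let $\Theta_e$ be the part of $T$ that joins the two sides of $e$. If $u$ and $v$ lie on opposite sides, then $|u-e|\,|v-e|\le|u-v|^2$. Young's inequality therefore gives
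\begin{equation}\label{eq:cut}
\Theta_e=w_eK_ew_e,\qquad\|K_e\|\le\sum_k|k|^{2\beta}|t_k| .
\end{equation}
This takes the place of the finite-dimensional vector $\Phi_n$ of Section~\ref{sec:rat}.

For an interval $\Gamma\subset\bbZ$, let $H_\Gamma$ be the compression of $H$ to $\Gamma$. Let $G_\Gamma(z)=(H_\Gamma-z)^{-1}$, extended by zero. We allow $\operatorname{Im}z>0$, and also real $z$ when $\Gamma$ is finite. In the second case the inverse exists almost surely.

\begin{lem}\label{lem:wegner}
Let $f,g\in\ell^2(\bbZ)$ act by multiplication. Then, uniformly in $\Gamma$ and $z$,
\[
\bbE\|fG_\Gamma(z)g\|^{1/2}\le C\big(\|f\|_2\|g\|_2\big)^{1/2}.
\]
\end{lem}

\begin{proof}
By homogeneity we may take $\|f\|_2=\|g\|_2=1$. Both functions are then dominated by one positive function of norm at most $2$, so we may assume $f=g>0$.

Let $\Gamma$ be finite and $z=E$ real. We use Wegner's estimate \cite{We}, \cite[Chapter~4]{AW}: if a self-adjoint matrix has fixed off-diagonal entries and independent diagonal entries with densities $\varrho_u$, the expected number of its eigenvalues in an interval of length $\ell$ is at most $\ell\sum_u\|\varrho_u\|_\infty$. For the matrix $f^{-1}(H_\Gamma-E)f^{-1}$ we have $\|\varrho_u\|_\infty\le Cf(u)^2$. Hence
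\[
\bbP\big(\|fG_\Gamma(E)f\|\ge y\big)\le C\|f\|_2^2/y,
\]
which gives the claim in this case.

For finite $\Gamma$, the function $\|fG_\Gamma(z)f\|^{1/2}$ is subharmonic in the upper half-plane. It is dominated by a multiple of $\operatorname{dist}(\operatorname{Re}z,\operatorname{spec}H_\Gamma)^{-1/2}$, so it is at most the Poisson integral of its boundary values. This settles $\operatorname{Im}z>0$. Infinite $\Gamma$ follow by strong resolvent convergence and Fatou's lemma.
\end{proof}

For cuts $p$ and $q$, define the \emph{transmission}
\[
D_\Gamma(p,q)=\|w_pG_\Gamma(z)w_q\| .
\]
It is symmetric in $p$ and $q$, because $G_\Gamma$ equals its transpose. Lemma~\ref{lem:wegner} gives
\begin{equation}\label{eq:apriori}
\bbE D_\Gamma(p,q)^{1/2}\le C,\qquad
\bbE D_\Gamma(p,q)^{1/2}\le C\ell^{-\varepsilon/4}\quad\text{if }\operatorname{dist}(\Gamma,p)\ge\ell .
\end{equation}

Suppose that a cut $e$ divides $\Gamma$ into a left part $\Gamma'$ and a right part $\Gamma''$. Let $D^0=\max(D_{\Gamma'},D_{\Gamma''})$ be the transmission for $G^0=G_{\Gamma'}\oplus G_{\Gamma''}$. The first-order and second-order resolvent identities, together with \eqref{eq:cut}, give
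\begin{align}
D_\Gamma(p,q)&\le D^0(p,q)+C\,D_\Gamma(p,e)\,D^0(e,q),\label{eq:c1}\\
D^0(p,q)&\le D_\Gamma(p,q)+C\,D^0(p,e)\,D_\Gamma(e,q),\label{eq:c2}\\
D_\Gamma(p,q)&\le D^0(p,q)+C\,D^0(p,e)\big(1+D_\Gamma(e,e)\big)D^0(e,q).\label{eq:c3}
\end{align}

\subsection{Strategy of the proof}

We use the Simon--Wolff criterion \cite{SW} in the following form. Suppose that $\mu$ is absolutely continuous and that, for Lebesgue almost every $E$,
\begin{equation}\label{eq:SW}
\sup_{\epsilon>0}\|(H-E-\ri\epsilon)^{-1}\delta_0\|<\infty\qquad\text{almost surely.}
\end{equation}
Then the spectral measure of $\delta_0$ is almost surely pure point. By stationarity the same holds for every $\delta_n$. We reach \eqref{eq:SW} in four steps.

\begin{description}
\item[Step 1] Show that the asymptotic velocity vanishes.
\item[Step 2] Deduce that, at almost every real energy, the transmission through a suitable sequence of intervals tends to zero.
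\item[Step 3] Improve this to a uniform power-law bound.
\item[Step 4] Bound $G_{[-L,L]}(E)\delta_0$ in $\ell^2$ along dyadic $L$.
\end{description}

\subsubsection{Step 1}

Let $X$ be the position operator.

\begin{prop}\label{prop:velocity}
If $\sum_k|k||t_k|<\infty$, then $\bbE\|X\re^{-\ri\tau H}\delta_0\|^2=o(\tau^2)$ as $\tau\to\infty$. No regularity of $\mu$ is needed.
\end{prop}

\begin{proof}
The velocity $J=\ri[H,X]=\ri[T,X]$ is bounded and does not depend on $V$. Put
\[
Q_\tau=\frac1\tau\int_0^\tau\re^{\ri uH}J\re^{-\ri uH}\,\rd u,
\qquad\text{so that}\qquad\re^{\ri\tau H}X\re^{-\ri\tau H}\delta_0=\tau Q_\tau\delta_0 .
\]
On bounded random operators that are covariant under translations, consider the scalar product $(F,F')=\bbE\langle F\delta_0,F'\delta_0\rangle$. Stationarity gives $(F,F)=(F^*,F^*)$. Hence conjugation by $\re^{\ri uH}$ extends to a strongly continuous unitary group on the completion.

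By von Neumann's ergodic theorem, $Q_\tau$ has the \emph{same} limit $Q$ as $\tau\to+\infty$ and as $\tau\to-\infty$, and $(Q,Q)=(J,Q)$. Since $\|Q_\tau\|\le\|J\|$, the convergence is almost surely strong along suitable sequences $\pm\tau_j$. Thus $Q$ is a bounded self-adjoint operator that commutes with $H$. Complex conjugation fixes $H$ and sends $Q_\tau$ to $-Q_{-\tau}$, so it sends $Q$ to $-Q$. We must show that $Q=0$.

\emph{The absolutely continuous part.} The statements above hold on a set of potentials of full measure. Since $\mu$ is not a point mass, almost every $V$ has a partner $V'$ in this set which differs from $V$ only at the site $0$, by some $\theta\neq0$. Let $H'$ and $Q'$ be the operators for $V'$. By the Kato--Rosenblum theorem, the wave operators
\[
\Omega_\pm=\operatorname*{s-lim}_{u\to\pm\infty}\re^{\ri uH'}\re^{-\ri uH}P_{\ac}(H)
\]
exist and are complete. For $\psi$ in the absolutely continuous subspace, $\re^{-\ri uH'}\Omega_\pm\psi-\re^{-\ri uH}\psi\to0$ as $u\to\pm\infty$. Average the matrix elements of $J$ over positive times for $\Omega_+$, and over negative times for $\Omega_-$. This gives
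\[
\Omega_\pm^*Q'\Omega_\pm=QP_{\ac}.
\]
By completeness $Q'\Omega_\pm=\Omega_\pm Q$. The scattering operator $S=\Omega_+^*\Omega_-$ therefore commutes with $Q$.

Let $\mathcal K$ be the cyclic subspace of $P_{\ac}\delta_0$ for $H$, and $F(z)=\langle\delta_0,(H-z)^{-1}\delta_0\rangle$. For a rank-one perturbation, $S=P_{\ac}$ on $\mathcal K^\perp$. On $\mathcal K$, the operator $S$ is the function
\[
E\longmapsto\frac{1+\theta\,\overline{F(E+\ri0)}}{1+\theta\,F(E+\ri0)}
\]
of $H$ \cite[Chapter~6]{Ya}. This function differs from $1$ wherever $\operatorname{Im}F(E+\ri0)>0$. So $\mathcal K$ is the closure of the range of $S-P_{\ac}$, and $Q$ preserves it. As $H$ has simple spectrum on $\mathcal K$, the restriction of $Q$ to $\mathcal K$ is a real function of $H$. It then commutes with complex conjugation. It also anticommutes with it, so it vanishes. Hence $QP_{\ac}\delta_0=0$. The same holds at every site, and $QP_{\ac}=0$.

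\emph{The singular part.} Let $\chi$ be the indicator function of $n\ge1$ and $J_0=\ri[H,\chi]$. The entries of $J_0$ are summable, so it has trace class. Exactly $|k|$ pairs $(x,x+k)$ straddle the cut $\frac12$, and stationarity gives
\[
(Q,Q)=(J,Q)=\bbE\tr(J_0Q).
\]
Fix the potential and $\delta>0$. Write $J_0=F_1+F_2$, where $F_1$ has finite rank $r$ and $\|F_2\|_1<\delta$. Cover a null set carrying the singular spectrum by disjoint intervals $I_j$ with $\sum_j|I_j|<\delta/(r+1)$, and let $P_j=1_{I_j}(H)$. Since $QP_{\ac}=0$, we have $Q=\sum_jP_jQP_j$.

Subtracting the midpoint of $I_j$ from $H$ shows that $\|P_jJ_0P_j\|\le|I_j|$. The singular values of $P_jJ_0P_j$ after the first $r$ are bounded by those of $P_jF_2P_j$. Consequently
\[
|\tr(J_0Q)|\le\|Q\|\sum_j\big(r|I_j|+\|P_jF_2P_j\|_1\big)\le2\delta\|Q\| .
\]
Thus $\tr(J_0Q)=0$, and $Q=0$.
\end{proof}

\subsubsection{Step 2}

\begin{lem}\label{lem:opaque}
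There is a sequence $m_j\to\infty$ such that, for almost every $z=E\in\bbR$,
\[
D_{[1,m_j]}\big(\tfrac12,m_j+\tfrac12\big)\longrightarrow0\qquad\text{in probability.}
\]
\end{lem}

\begin{proof}
By Plancherel's theorem and Proposition~\ref{prop:velocity}, as $\epsilon\to0$,
\[
\sum_nn^2\int\bbE|G_\bbZ(0,n;E+\ri\epsilon)|^2\,\rd E
=2\pi\int_0^\infty\re^{-2\epsilon\tau}\,\bbE\|X\re^{-\ri\tau H}\delta_0\|^2\,\rd\tau=o(\epsilon^{-3}).
\]
Fix $j$, take $\epsilon=1/(jN)$ and let $N\to\infty$. The sum of the integrals over $n\ge N/2$, without the weight $n^2$, is then $o(N)$. Averaging over $m\in[N,2N]$, we find $m_j\ge j$ and $\epsilon_j>0$ such that
\[
\epsilon_jm_j\le\frac2j,\qquad\sum_{|i|\le j}\int\bbE|G_\bbZ(0,m_j+i;E+\ri\epsilon_j)|^2\,\rd E\le2^{-j}.
\]
Put $z_j=E+\ri\epsilon_j$. For almost every $E$, and all fixed $u,v\in\bbZ$, it follows that $G_\bbZ(u,m_j+v;z_j)\to0$ in probability. Fix such an $E$, and write $p=\frac12$, $q=m_j+\frac12$ and $U=[1,m_j]$.

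Truncate $w_p$ and $w_q$ to a fixed number of sites around their cuts. By Lemma~\ref{lem:wegner} the remainder is small in probability, uniformly in $j$, when that number is large. Hence $D_\bbZ(p,q)\to0$ in probability at $z_j$. By \eqref{eq:apriori} all transmissions are bounded in probability. Inequality \eqref{eq:c2} with $e=p$ then gives $D_{[1,\infty)}(p,q)\to0$. Its transpose with $e=q$ gives $D_U(p,q)\to0$, still at $z_j$.

It remains to move to the real axis. By the resolvent identity,
\[
\|w_p\big(G_U(E)-G_U(z_j)\big)w_q\|\le\epsilon_j\,\|w_pG_U(E)1_U\|\,\|1_UG_U(z_j)w_q\| .
\]
By Lemma~\ref{lem:wegner}, each of the two norms on the right is $O(m_j^{1/2})$ in probability. Since $\epsilon_jm_j\to0$, the lemma follows.
\end{proof}

\subsubsection{Step 3}

Fix a real energy $E$ as in Lemma~\ref{lem:opaque}. Define the non-increasing function
\[
\mathsf a(\ell)=\sup\big\{\bbE D_\Gamma(p,q)^{1/20}\ :\ \Gamma\text{ a finite interval},\ q-p\ge\ell\big\}.
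\]

\begin{lem}\label{lem:poly}
There are $C,c>0$, depending on $E$, such that $\mathsf a(\ell)\le C\ell^{-c}$.
\end{lem}

\begin{proof}
Call a transmission \emph{$\ell$-remote} if its interval is at distance at least $\ell$ from one of its two cuts. We write $\mathcal R_\ell$ for any sum of a bounded number of products of at most three transmissions, with bounded coefficients, where each product has an $\ell$-remote factor. By \eqref{eq:apriori} and H\"older's inequality,
\begin{equation}\label{eq:remote}
\bbE\mathcal R_\ell^{1/20}\le C\ell^{-\varepsilon/40}.
\end{equation}

We first show that $\mathsf a(\ell)\to0$. Let $m=m_j$ and $q-p\ge3m$. Put $e=p+m$ and $e'=p+2m$, and let $U$ be the set of integers between $e$ and $e'$. If $\Gamma$ does not contain $U$, it lies to the left of $e'$ or to the right of $e$, and $D_\Gamma(p,q)$ is $m$-remote. Otherwise let $\Gamma''$ be the part of $\Gamma$ to the right of $e$. Apply \eqref{eq:c1} to $\Gamma$ at $e$, and its transpose to $\Gamma''$ at $e'$:
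\[
D_\Gamma(p,q)\le\mathcal R_m+C\,D_\Gamma(p,e)D_{\Gamma''}(e,q)
\le\mathcal R_m+C\,D_\Gamma(p,e)\,D_U(e,e')\,D_{\Gamma''}(e',q).
\]
H\"older's inequality now gives
\[
\mathsf a(3m)\le Cm^{-\varepsilon/40}+C\big(\bbE D_U(e,e')^{3/20}\big)^{1/3}.
\]
The last term tends to zero by Lemma~\ref{lem:opaque}, stationarity and the uniform integrability provided by \eqref{eq:apriori}.

Next let $q-p\ge2\ell$, and cut $\Gamma$ at $e=p+\ell$ into $\Gamma'$ and $\Gamma''$. By \eqref{eq:c3},
\[
D_\Gamma(p,q)\le\mathcal R_\ell+C\,D_{\Gamma'}(p,e)\,D_{\Gamma''}(e,q)\,\big(1+D_\Gamma(e,e)\big).
\]
The factors $D_{\Gamma'}(p,e)$ and $D_{\Gamma''}(e,q)$ are independent. H\"older's inequality with exponents $10/9$ and $10$ bounds the moment of order $1/20$ of the last product by
\[
C\big(\bbE D_{\Gamma'}(p,e)^{1/18}\;\bbE D_{\Gamma''}(e,q)^{1/18}\big)^{9/10}.
\]
Interpolating between the orders $1/20$ and $1/2$, each of these two moments is at most $C\mathsf a(\ell)^{80/81}$. Therefore
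\[
\mathsf a(2\ell)\le C\mathsf a(\ell)^{16/9}+C\ell^{-\varepsilon/40}.
\]
For large $\ell$ the first term is at most $\frac12\mathsf a(\ell)$. Iteration gives the claim.
\end{proof}

\subsubsection{Step 4}

Let $L$ run over the powers of $2$, and put
\[
G_L=G_{[-L,L]}(E),\qquad\psi_L=G_L\delta_0,\qquad W_L=w_{-L-1/2}+w_{L+1/2}.
\]
As in \eqref{eq:cut}, the block of $T$ from $[-L,L]$ to its complement has the form $W_L\widetilde K_LW_L$, with $\|\widetilde K_L\|\le C$. Hence
\begin{equation}\label{eq:psi}
\psi_{2L}=\psi_L-G_{2L}W_L\widetilde K_LW_L\psi_L .
\end{equation}
Choose $\delta>0$ with $\frac12+3\delta<\beta$. By Lemma~\ref{lem:wegner}, $\bbE\|G_{2L}W_L\|^{1/2}\le CL^{1/4}$. The norm $\|W_{2L}G_{2L}W_L\|$ is at most a sum of four transmissions between cuts at distance at least $L$, so Lemma~\ref{lem:poly} applies to it. Decrease $\delta$ if necessary. Markov's inequality and the Borel--Cantelli lemma then show that almost surely, for all large $L$,
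\[
\|G_{2L}W_L\|\le L^{1/2+\delta},\qquad\|W_{2L}G_{2L}W_L\|\le L^{-\delta}.
\]
Also $\|W_{2L}\psi_L\|\le2L^{-\beta}\|\psi_L\|$, because $\psi_L$ is supported in $[-L,L]$. Set
\[
Y_L=\|\psi_L\|,\qquad Z_L=L^{1/2+2\delta}\|W_L\psi_L\| .
\]
Inserting these bounds in \eqref{eq:psi}, we obtain for large $L$
\[
Y_{2L}\le Y_L+CL^{-\delta}Z_L,\qquad Z_{2L}\le CL^{-\delta}(Y_L+Z_L).
\]
The product of the factors $1+CL^{-\delta}$ over dyadic $L$ converges. So $\sup_LY_L<\infty$ almost surely.

For every $\epsilon>0$, the spectral theorem gives $\|G_{[-L,L]}(E+\ri\epsilon)\delta_0\|\le Y_L$. By strong resolvent convergence,
\[
\|(H-E-\ri\epsilon)^{-1}\delta_0\|\le\sup_LY_L .
\]
This is \eqref{eq:SW}, and Theorem~\ref{thm:power} is proved.\qed

\subsection{Further questions}

The two theorems leave three cases open.

First, for a Bernoulli potential and a symbol that is not rational, we obtain only the absence of ballistic transport, by Proposition~\ref{prop:velocity}. The density of $\mu$ enters through Lemma~\ref{lem:wegner} and the Simon--Wolff criterion. In Section~\ref{sec:rat} it is the factorization \eqref{eq:intro} that makes a density unnecessary.

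Secondly, Steps 2--4 work at almost every energy, with constants that depend on the energy. Theorem~\ref{thm:power} therefore does not assert dynamical localization.

Thirdly, both proofs use that $T$ is real, and Section~\ref{sec:power} needs $w_e\in\ell^2$. We make no claim for complex hopping, or for decay exponents $r\le2$.

\begin{thebibliography}{99}
\small
\bibitem{AM} M.~Aizenman, S.~Molchanov, \emph{Localization at large disorder and at extreme energies: an elementary derivation}, Comm. Math. Phys. 157 (1993), 245--278.
\bibitem{AW} M.~Aizenman, S.~Warzel, \emph{Random Operators}, Grad. Stud. Math. 168, AMS, 2015.
\bibitem{AK} J.~Asch, A.~Knauf, \emph{Motion in periodic potentials}, Nonlinearity 11 (1998), 175--200.
\bibitem{BQ} Y.~Benoist, J.-F.~Quint, \emph{Random Walks on Reductive Groups}, Springer, 2016.
\bibitem{BH} F.~Beukers, G.~Heckman, \emph{Monodromy for the hypergeometric function ${}_nF_{n-1}$}, Invent. Math. 95 (1989), 325--354.
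\bibitem{BDS} J.~Biddle, S.~Das Sarma, Phys. Rev. Lett. 104 (2010), 070601.
\bibitem{BL} P.~Bougerol, J.~Lacroix, \emph{Products of Random Matrices with Applications to Schr\"odinger Operators}, Birkh\"auser, 1985.
\bibitem{BS} J.~Bourgain, W.~Schlag, \emph{Anderson localization for Schr\"odinger operators on $\bbZ$ with strongly mixing potentials}, Comm. Math. Phys. 215 (2000), 143--175.
\bibitem{BCRR} A.~Brini, G.~Carlet, S.~Romano, P.~Rossi, \emph{Rational reductions of the 2D-Toda hierarchy and mirror symmetry}, arXiv:1401.5725.
\bibitem{B+} V.~Bucaj, D.~Damanik, J.~Fillman, V.~Gerbuz, T.~VandenBoom, F.~Wang, Z.~Zhang, Trans. Amer. Math. Soc. 372 (2019), 3619--3667.
\bibitem{CP} R.~Carey, J.~Pincus, \emph{Unitary equivalence modulo the trace class for self-adjoint operators}, Amer. J. Math. 98 (1976), 481--514.
\bibitem{CKM} R.~Carmona, A.~Klein, F.~Martinelli, \emph{Anderson localization for Bernoulli and other singular potentials}, Comm. Math. Phys. 108 (1987), 41--66.
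\bibitem{GM} I.~Goldsheid, G.~Margulis, \emph{Lyapunov indices of a product of random matrices}, Russian Math. Surveys 44:5 (1989), 11--71.
\bibitem{GS} M.~Goldstein, W.~Schlag, Ann. of Math. 154 (2001), 155--203.
\bibitem{JL} V.~Jak\v si\'c, Y.~Last, \emph{Spectral structure of Anderson type Hamiltonians}, Invent. Math. 141 (2000), 561--577.
\bibitem{JM} V.~Jak\v si\'c, S.~Molchanov, \emph{Localization for one dimensional long range random Hamiltonians}, Rev. Math. Phys. 11 (1999), 103--135.
\bibitem{JZ} S.~Jitomirskaya, X.~Zhu, \emph{Large deviations of the Lyapunov exponent and localization for the 1D Anderson model}, Comm. Math. Phys. 370 (2019), 311--324.
\bibitem{Ka} I.~Kachkovskiy, \emph{On transport properties of isotropic quasiperiodic XY spin chains}, Comm. Math. Phys. 345 (2016), 659--673.
\bibitem{KLS} A.~Klein, J.~Lacroix, A.~Speis, \emph{Localization for the Anderson model on a strip with singular potentials}, J. Funct. Anal. 94 (1990), 135--155.
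\bibitem{KS} H.~Kunz, B.~Souillard, Comm. Math. Phys. 78 (1980), 201--246.
\bibitem{LSZ} S.~Liu, Y.~Shi, Z.~Zhang, preprints on the Anderson--Bernoulli model with long-range hopping, 2025--2026.
\bibitem{MS} D.~Macera, S.~Sodin, \emph{Anderson localisation for quasi-one-dimensional random operators}, Ann. Henri Poincar\'e 23 (2022), 4227--4247.
\bibitem{SS} B.~Simon, T.~Spencer, \emph{Trace class perturbations and the absence of absolutely continuous spectra}, Comm. Math. Phys. 125 (1989), 113--125.
\bibitem{SW} B.~Simon, T.~Wolff, \emph{Singular continuous spectrum under rank one perturbations and localization for random Hamiltonians}, Comm. Pure Appl. Math. 39 (1986), 75--90.
\bibitem{Th} D.~Thouless, \emph{Electrons in disordered systems and the theory of localization}, Phys. Rep. 13 (1974), 93--142.
\bibitem{We} F.~Wegner, \emph{Bounds on the density of states in disordered systems}, Z. Phys. B 44 (1981), 9--15.
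\bibitem{Ya} D.~Yafaev, \emph{Mathematical Scattering Theory: General Theory}, AMS, 1992.
\bibitem{YO} C.~Yeung, Y.~Oono, Europhys. Lett. 4 (1987), 1061.
\end{thebibliography}

\end{document}
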